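# Instance optimality and exponential convergence of an hp-adaptive algorithm for nonlinear operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quasilinear elliptic equations with a strongly monotone and Lipschitz-continuous nonlinearity in two and three dimensions, together with an algorithm that chooses the mesh, the local polynomial degrees, and the number of linearization steps. We prove that its output is instance optimal among all conforming $hp$ finite element spaces on bisection meshes. The constants are independent of the degrees, the data, and the nonlinearity. The cost is polynomial in the size of the best $hp$-approximation of solution, flux, and load. The main tool is a description of optimal conforming $hp$-meshes as minimum cuts in an infinite network, of which only a small part has to be explored. For a natural class of analytic nonlinearities on polygons, we further prove weighted analytic regularity of the solution, whose gradient may be unbounded. For these problems, the algorithm converges like $\exp(-bN^{1/3})$ in the number $N$ of degrees of freedom, and it reaches accuracy $\delta$ at a cost polynomial in $|\log\delta|$.

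## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a Lipschitz polygon or polyhedron and $f\in L^2(\Omega)$. We seek $u^\star\in H^1_0(\Omega)$ with

$$-\operatorname{div}A(x,\nabla u^\star)=f\quad\text{in }\Omega. \tag{1.1}$$

Haberl, Praetorius, Schimanko, and Vohralík [HPSV21] proved that an adaptive algorithm with inexact solvers solves such problems at the best rate available to piecewise affine functions. In the plane, this generically means a cost of order $\delta^{-2}$ for accuracy $\delta$. We ask whether an algorithm can also choose the local degrees, compete with every $hp$-discretization, and thereby reduce this cost to a power of $|\log\delta|$. Our algorithm has the form

$$\boxed{\text{linearize / estimate / refine}}\ \longrightarrow\ \boxed{\text{select mesh and local degrees by a minimum cut}}$$

### 1.1. Finite element approximation and Banach–Picard iteration

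We assume that $A$ is measurable in $x$, that $A(\cdot,0)\in L^2(\Omega)^d$, and that

$$(A(x,\xi)-A(x,\zeta))\cdot(\xi-\zeta)\ge\alpha|\xi-\zeta|^2,\qquad |A(x,\xi)-A(x,\zeta)|\le L|\xi-\zeta| \tag{1.2}$$

with $0<\alpha\le L$. No potential is required. Write $|||v|||:=\|\nabla v\|_{L^2(\Omega)}$ and

$$\operatorname{Res}(v)(y):=(f,y)-(A(\cdot,\nabla v),\nabla y).$$

For a finite element space $X$ and $v\in X$, let $z\in X$ be the Riesz representative of $\operatorname{Res}(v)|_X$, so that $|||z|||=\|\operatorname{Res}(v)\|_{X'}$. The Banach–Picard map

$$\Phi(v):=v+\alpha L^{-2}z \tag{1.3}$$

is a contraction with factor $(1-\alpha^2/L^2)^{1/2}$, and its fixed point is the Galerkin solution in $X$ [Zei90, §25.4].

### 1.2. Fully adaptive algorithm

The first stage runs mesh-refinement and linearization for several uniform degrees, under a common budget that is repeatedly doubled. It stops when a guaranteed error bound falls below $\delta$. The second stage compresses the result by minimizing a weighted sum of local errors and local dimensions over all conforming bisection meshes and all degree distributions within the budget. This infinite minimization is carried out exactly, in polynomial time.

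### 1.3. Previous contributions

For fixed polynomial degree, the theory is well developed. The parameter restrictions of [HPSV21] are relaxed in [MPS24], an estimator based on elliptic reconstruction is analyzed in [BGLP26], and quasi-orthogonality without a potential is proved in [FN26]. For the Poisson problem, [DKS16] proves instance optimality, [DS26] admits every bulk parameter below one, and [CDGV26] obtains optimal $h$-adaptive rates with degree-robust constants. In all these works the competing spaces have a fixed degree.

Contraction of $hp$-adaptive loops for linear problems is studied in, e.g., [DH07, DV23]. The closest work to ours is that of Canuto, Nochetto, Stevenson, and Verani [CNSV17]. They alternate error reduction with Binev's near-best $hp$ tree approximation [Bin18] and prove instance optimality for linear problems in one and two dimensions. In two dimensions, three gaps remain:

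- The near-best partition is non-conforming, and its conforming closure can be larger by an unbounded factor.
- Passing to continuous functions loses a logarithmic factor in the degree.
- The total work is not bounded.

Near-best conforming meshes for fixed degree are constructed in [BFV23].

Exponential convergence on polygons rests on weighted analytic regularity. This is classical for linear equations [GB86, BG88] and known for certain equations with a linear principal part [MS20, HS24]. Polylogarithmic cost on a priori geometric meshes is proved for semilinear equations in [HHSW25]. For quasilinear equations, exponential convergence has been observed numerically [HSW08], but we know of no proof in the presence of corner singularities.

We borrow several ideas. Solving and then coarsening goes back to [BDD04, CNSV17], and penalized tree pruning to [CLG89]. Conforming bisection meshes are described by precedence constraints in [DKS16]. Picard [Pic76] reduced optimization under such constraints to a minimum cut, and [OZ14] localizes flow computations by giving each node a small sink. Our marking rule is a version of the pricing method for covering problems [BE81]. A degree-robust localization related to Lemma 9 appears in [CDGV26].

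### 1.4. Main results: instance optimality, polynomial cost, and exponential convergence

Let $N(\delta)$ be the size of the smallest conforming $hp$-mesh on which $u^\star$ can be approximated to accuracy $\delta$. Theorem 3 states that the computed $hp$-mesh $\mathcal D_\delta$ and function $u_\delta$ satisfy

$$|||u^\star-u_\delta|||\le C_{\rm err}\,\delta,\qquad |\mathcal D_\delta|\le C_{\rm opt}\,N(\delta),$$

with constants depending only on the initial mesh. No data oscillation enters this estimate. Theorem 4 states that the cost is polynomial. Together they close the three gaps above, also for nonlinear problems and in three dimensions.

Theorem 5 establishes weighted analytic regularity for quasilinear equations on polygons. Its key step is a Harnack inequality for $1+|\nabla u^\star|$ near a corner. Theorem 6 concludes that

$$|||u^\star-u_\delta|||\le C\exp(-b|\mathcal D_\delta|^{1/3})$$

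at a cost polynomial in $|\log\delta|$. No smallness of the data or of the nonlinearity is assumed.

### 1.5. Outline

Section 2 states the algorithm and the theorems, and Section 3 collects auxiliary results. Sections 4–7 prove Theorems 3–6. Section 8 gives examples and the limits of the analysis. In proofs, $\lesssim$ and $\simeq$ hide constants with the dependencies named in the statement being proved.

## 2. Adaptive algorithm and main results

### 2.1. Mesh-refinement

Let $\mathcal T_0$ be a conforming simplicial mesh of $\Omega$ that satisfies the matching condition of [Ste08] for newest vertex bisection. Let $\mathbb F$ be the infinite binary forest of its closed simplices and their descendants. Let $\mathbb T$ be the set of finite conforming meshes with elements in $\mathbb F$. We write $\texttt{refine}(\mathcal T,\mathcal M)$ for the coarsest refinement in $\mathbb T$ in which all $T\in\mathcal M$ are bisected.

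We use three facts from [BDD04, Ste08]. The simplices in $\mathbb F$ are uniformly shape regular. The simplices of any one generation form a conforming mesh. Finally, if $\mathcal T_{\ell+1}=\texttt{refine}(\mathcal T_\ell,\mathcal M_\ell)$ for all $\ell$, then

$$\#\mathcal T_\ell-\#\mathcal T_0\le C_{\rm mesh}\sum_{i<\ell}\#\mathcal M_i. \tag{2.1}$$

For $T\in\mathcal T$, put $h_T:=\operatorname{diam}T$ and $\mathcal T[T]:=\{T'\in\mathcal T:T'\cap T\neq\emptyset\}$. Shape regularity gives $\#\mathcal T[T]\le C_{\rm nb}$.

### 2.2. Finite element spaces and best approximation

An *$hp$-mesh* is a pair $\mathcal D=(\mathcal T,p)$ with $\mathcal T\in\mathbb T$ and degrees $p_T\ge1$. Its space and its size are

$$X(\mathcal D):=\{v\in H^1_0(\Omega):v|_T\in\mathbb P_{p_T}\text{ for all }T\in\mathcal T\},\qquad |\mathcal D|:=\sum_{T\in\mathcal T}p_T^d.$$

The size is equivalent to the number of local polynomial coefficients. For a constant degree $q$, we write $X(\mathcal T,q)$. We also define

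$$\mathcal D^+:=(\mathcal T,p^+),\qquad p^+_T:=1+\max_{T'\in\mathcal T[T]}p_{T'},\qquad\text{so that}\quad|\mathcal D^+|\le2^dC_{\rm nb}|\mathcal D|. \tag{2.2}$$

Our benchmark is

$$N(\delta):=\min\Big\{|\mathcal D|:\min_{v\in X(\mathcal D)}|||u^\star-v|||\le\delta\Big\}.$$

The cost also depends on the flux $\sigma^\star:=A(\cdot,\nabla u^\star)$ and on $f$. With the elementwise $L^2$-projection $\Pi_q$ onto $\mathbb P_q$, set

$$\operatorname{osc}(T,q)^2:=\|(1-\Pi_{q-1})\sigma^\star\|_T^2+h_T^2\|(1-\Pi_{q-1})f\|_T^2,$$

$$\operatorname{Err}(\mathcal D)^2:=\min_{v\in X(\mathcal D)}|||u^\star-v|||^2+\sum_{T\in\mathcal T}\operatorname{osc}(T,p_T)^2.$$

Let $N_{\rm tot}(\delta)$ be the smallest size of an $hp$-mesh with $\operatorname{Err}(\mathcal D)\le\delta$. Let $N_{\rm unif}(\delta)$ be the same minimum over constant degrees. Both are finite by density. Raising all degrees to the largest one shows that

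$$N(\delta)\le N_{\rm tot}(\delta)\le N_{\rm unif}(\delta)\le N_{\rm tot}(\delta)^2. \tag{2.3}$$

### 2.3. Error estimator

Let $\Sigma(\mathcal T,q)$ be the set of $H(\operatorname{div})$-conforming Raviart–Thomas fields $\tau$ of order $q$ with $-\operatorname{div}\tau=\Pi_qf$. For $v\in X(\mathcal T,q)$, put $a:=A(\cdot,\nabla v)$ and let $\tau_v$ minimize $\|a-\tau\|_\Omega$ over $\Sigma(\mathcal T,q)$. The indicators are

$$\eta(T)^2:=\|a-\tau_v\|_T^2+\|(1-\Pi_{q-1})a\|_T^2+h_T^2\|(1-\Pi_{q-1})f\|_T^2.$$

We abbreviate $\eta(\mathcal U)^2:=\sum_{T\in\mathcal U}\eta(T)^2$ and $\eta:=\eta(\mathcal T)$.

### 2.4. Adaptive algorithm

**Algorithm 1.** **Input:** a tolerance $\delta>0$.

**(i) Error reduction.** For $m=1,2,4,\dots$ and each $q=1,2,4,\dots$ with $q^d\le m$, perform the following *run*. Set $\mathcal T:=\mathcal T_0$ and $v:=0$, and let every simplex $K$ start with the account $c(K):=0$. Repeat (a)–(d) $m/q^d$ times.

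- (a) While $\|\operatorname{Res}(v)\|_{X(\mathcal T,q)'}>\alpha\delta/m$, replace $v$ by $\Phi(v)\in X(\mathcal T,q)$.
- (b) Compute the indicators. If $2\eta\le\alpha\delta$, set $w:=v$ and go to (ii).
- (c) For each $T\in\mathcal T$, add $\eta(\mathcal T[T])^2/\eta^2$ to $c(T)$.
- (d) Set $\mathcal M:=\{T\in\mathcal T:c(T)\ge1\}$ and $\mathcal T:=\texttt{refine}(\mathcal T,\mathcal M)$.

**(ii) Selection of mesh and degrees.** For $K\in\mathbb F$, let $e(K,p):=\min_{\pi\in\mathbb P_p}\|\nabla(w-\pi)\|_K$. For $m=1,2,4,\dots$, define

$$g_m(K):=\min_{1\le p^d\le m}\Big(p^d+\big\lceil m\,\delta^{-2}e(K,p)^2\big\rceil\Big),\qquad G_m(\mathcal T):=\#\mathcal T-\#\mathcal T_0+\sum_{T\in\mathcal T}g_m(T).$$

Use the procedure of Proposition 11 to decide whether $\min_{\mathbb T}G_m\le7m$. For the first $m$ for which this holds, let $\mathcal D=(\mathcal T,p)$ consist of a minimizer $\mathcal T$ and degrees $p_T$ attaining $g_m(T)$.

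**(iii) Output:** $\mathcal D_\delta:=\mathcal D^+$ and the $|||\cdot|||$-best approximation $u_\delta$ of $w$ in $X(\mathcal D_\delta)$.

We measure cost in arithmetic operations on real numbers, and linear systems are solved directly. As in [HPSV21], quadrature is not analyzed. For given polynomials $v,\tau,\pi$, each of the element integrals of $A(\cdot,\nabla v)\cdot\tau$, $|A(\cdot,\nabla v)|^2$, $f\pi$, and $f^2$ counts as one operation.

### 2.5. Main results

The stopping criterion in (b) is justified by a guaranteed bound.

**Proposition 2 (reliability).** *For all $v\in X(\mathcal T,q)$ and $y\in H^1_0(\Omega)$,*

$$|\operatorname{Res}(v)(y)|\le2\sum_{T\in\mathcal T}\eta(T)\|\nabla y\|_T\qquad\text{and}\qquad\alpha|||u^\star-v|||\le2\eta. \tag{2.4}$$

**Theorem 3 (instance optimality).** *Suppose (1.2). For every $\delta>0$, Algorithm 1 terminates, and*

$$|||u^\star-u_\delta|||\le C_{\rm err}\,\delta,\qquad|\mathcal D_\delta|\le C_{\rm opt}\,N(\delta).$$

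*The constants depend only on $\mathcal T_0$.*

Thus, on every $hp$-mesh of size less than $|\mathcal D_\delta|/C_{\rm opt}$, the best approximation error exceeds $|||u^\star-u_\delta|||/C_{\rm err}$. An exhaustive search would also achieve this, so the following bound is essential.

**Theorem 4 (overall computational cost).** *Suppose (1.2). There are $c_\star\in(0,1]$ and $C>0$, depending only on $\mathcal T_0,\alpha,L$, and an absolute constant $s$ with the following property. Put*

$$N_\delta:=N_{\rm unif}(c_\star\delta),\qquad\Lambda_\delta:=\log\big(2+N_\delta+\|\operatorname{Res}(0)\|_{H^{-1}(\Omega)}/\delta\big).$$

*Then all finite element spaces in Algorithm 1 have dimension at most $CN_\delta$, there are at most $CN_\delta\Lambda_\delta$ Banach–Picard steps, and the total cost is at most $CN_\delta^s\Lambda_\delta$.*

By (2.3), the cost is also polynomial in $N_{\rm tot}(c_\star\delta)$.

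For the remaining results, let $d=2$ and let $r(x)$ be the distance from $x$ to the corners of $\Omega$. We make the following assumption.

**(A)** The load $f$ is real-analytic near $\overline\Omega$, and $A=A(\xi)$ is independent of $x$. There are $\kappa,L_1>0$ such that, for each $\xi\in\mathbb R^2$, the map $A$ extends holomorphically to $\{\zeta\in\mathbb C^2:|\zeta-\xi|<\kappa(1+|\xi|)\}$, with $|DA|\le L_1$ there.

**Theorem 5 (weighted analytic regularity).** *Let $d=2$ and suppose (1.2) and (A). There are $\gamma\in(0,1)$ and $c_1,C>0$, depending only on $\Omega,A,f$, with the following property. For each $x\in\Omega$, the functions $u^\star$ and $\sigma^\star$ extend holomorphically from a neighborhood of $x$ to the complex ball of radius $c_1r(x)$ around $x$, and there*

$$|\nabla u^\star|+|\sigma^\star|\le C\,r(x)^{\gamma-1}.$$

By Cauchy's estimates, this gives $|D^n\nabla u^\star|\le\widetilde C^{n+1}n!\,r^{\gamma-1-n}$ for all $n\ge0$.

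**Theorem 6 (exponential convergence at polylogarithmic cost).** *Under the assumptions of Theorem 5, there are $b,C>0$, depending only on $\mathcal T_0,A,f$, such that for all $0<\delta\le1/2$,*

$$|\mathcal D_\delta|\le C|\log\delta|^3,\qquad|||u^\star-u_\delta|||\le C\exp\big(-b|\mathcal D_\delta|^{1/3}\big),$$

*and the total cost is at most $C|\log\delta|^{3s+1}$.*

## 3. Auxiliary results

### 3.1. Degree-robust estimates

We use three published results for $d\in\{2,3\}$. Their constants depend on $\mathcal T_0$ but not on $\mathcal T\in\mathbb T$ or $q\ge1$. For a vertex $z$, let $\psi_z$ be the hat function and $\Omega_z$ the patch. Let $\nabla_{\mathcal T}$ be the elementwise gradient.

**(P1)** [BPS09, EV15, EV20]; see also [CV25] for boundary patches. If $\pi$ is piecewise polynomial of degree $q$ on $\Omega_z$, there is a piecewise polynomial $y_z\in H^1_0(\Omega_z)$ of degree $q+1$ with

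$$\|\nabla_{\mathcal T}(\psi_z\pi-y_z)\|_{\Omega_z}\le C\min_{y\in H^1_0(\Omega_z)}\|\nabla_{\mathcal T}(\psi_z\pi-y)\|_{\Omega_z}.$$

**(P2)** [EGSV22], the degree-robust one-sided bound, applied to $\sigma^\star\in H(\operatorname{div},\Omega)$:

$$\min_{\tau\in\Sigma(\mathcal T,q)}\|\sigma^\star-\tau\|_\Omega^2\le C\sum_{T\in\mathcal T}\operatorname{osc}(T,q)^2.$$

**(P3)** [SMPZ08]. Every $y\in X(\mathcal T,q)$ can be written as $y=y_0+\sum_zy_z$, with $y_0\in X(\mathcal T,1)$, with $y_z\in X(\mathcal T,q)$ supported in $\overline{\Omega_z}$, and with

$$|||y_0|||^2+\sum_z|||y_z|||^2\le C|||y|||^2.$$

The next lemma is the usual potential reconstruction argument.

**Lemma 7.** *For every $hp$-mesh $\mathcal D=(\mathcal T,p)$ and every $v\in H^1_0(\Omega)$,*

$$\min_{y\in X(\mathcal D^+)}|||v-y|||^2\le C_{\rm pot}^2\sum_{T\in\mathcal T}\min_{\pi\in\mathbb P_{p_T}}\|\nabla(v-\pi)\|_T^2,$$

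*where $C_{\rm pot}$ depends only on $\mathcal T_0$.*

*Proof.* Let $\pi|_T$ be the local minimizer with the same mean as $v|_T$. Apply (P1) on each patch, with $q$ the largest degree in that patch. Since $\psi_zv\in H^1_0(\Omega_z)$, the elementwise Poincaré inequality gives

$$\|\nabla_{\mathcal T}(\psi_z\pi-y_z)\|_{\Omega_z}\lesssim\|\nabla_{\mathcal T}(\psi_z(\pi-v))\|_{\Omega_z}\lesssim\|\nabla_{\mathcal T}(\pi-v)\|_{\Omega_z}.$$

The sum $y:=\sum_zy_z$ lies in $X(\mathcal D^+)$, and $\pi-y=\sum_z(\psi_z\pi-y_z)$. Finite overlap and the triangle inequality finish the proof. ∎

### 3.2. Conforming meshes as closed sets

For $K\in\mathbb F$, let $P(K)$ be the set of simplices of the same generation that contain the refinement edge of $K$. This set has bounded cardinality. Since the next generation is conforming, all members of $P(K)$ have that same refinement edge.

Call $S\subset\mathbb F$ *closed* if $K\in S$ implies that $P(K)\subset S$ and that the parent of $K$, if there is one, lies in $S$. For $\mathcal T\in\mathbb T$, let $S(\mathcal T)$ be the set of strict ancestors of its elements. Then $\#S(\mathcal T)=\#\mathcal T-\#\mathcal T_0$.

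**Lemma 8.** *The map $\mathcal T\mapsto S(\mathcal T)$ is a bijection from $\mathbb T$ onto the finite closed subsets of $\mathbb F$.*

*Proof.* The map is injective, and $S(\mathcal T)$ contains the parents of its members. Let $K\in S(\mathcal T)$. The midpoint $z$ of its refinement edge is a vertex of $\mathcal T$. If some $K'\in P(K)$ were not in $S(\mathcal T)$, then $K'$ or one of its ancestors would be an element of $\mathcal T$ that contains $z$ but does not have $z$ as a vertex. This contradicts conformity. Hence $S(\mathcal T)$ is closed.

Conversely, a finite closed set $S$ is a disjoint union of sets $P(K)$. Starting from $\mathcal T_0$, bisect these sets one at a time, in order of generation. When $P(K)$ is reached, all its members belong to the current mesh, because their parents lie in $S$. They cover a relative neighborhood of the midpoint of their common edge, so they are exactly the elements containing this edge. Bisecting all of them preserves conformity. ∎

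### 3.3. Proof of Proposition 2 and localization of the estimator

*Proof of Proposition 2.* Integration by parts gives

$$\operatorname{Res}(v)(y)=(\tau_v-a,\nabla y)+(f-\Pi_qf,y).$$

The function $f-\Pi_qf$ has mean zero on each element. The Poincaré inequality on convex sets therefore yields the first bound. The second follows from $\alpha|||u^\star-v|||^2\le\operatorname{Res}(v)(u^\star-v)$. ∎

**Lemma 9.** *Let $\mathcal T,\mathcal T_*\in\mathbb T$, let $q\ge p\ge1$ be constant degrees, and let $v\in X(\mathcal T,q)$. Put $\mathcal R:=\mathcal T\cap S(\mathcal T_*)$ and $\mathcal R^+:=\bigcup_{T\in\mathcal R}\mathcal T[T]$. Then*

$$\eta\le C_{\rm loc}\Big(\operatorname{Err}(\mathcal T_*,p)+\eta(\mathcal R^+)+\|\operatorname{Res}(v)\|_{X(\mathcal T,q)'}\Big),$$

*where $C_{\rm loc}\ge1$ depends only on $\mathcal T_0,\alpha,L$.*

*Proof.* **Step 1.** By Lemma 8, the set $S(\mathcal T)\cup S(\mathcal T_*)$ defines a mesh $\widehat{\mathcal T}\in\mathbb T$. It satisfies $\mathcal T\setminus\widehat{\mathcal T}=\mathcal R$. Let $v_*$ be the best approximation of $u^\star$ in $X(\mathcal T_*,p)$. Decompose

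$$v_*-v=y_0+\sum_zy_z$$

by (P3) on $\widehat{\mathcal T}$. With the Scott–Zhang projector $J$ onto $X(\mathcal T,1)$, put

$$y:=(y_0-Jy_0)+\sum_{z\in\bigcup\mathcal R}y_z.$$

If $z\notin\bigcup\mathcal R$, its patches in $\mathcal T$ and $\widehat{\mathcal T}$ coincide. Hence $v_*-v-y\in X(\mathcal T,q)$. Moreover, $y$ vanishes outside $\bigcup\mathcal R^+$, and $|||y|||\lesssim|||v_*-v|||$.

Write $u^\star-v=(u^\star-v_*)+y+(v_*-v-y)$. By (1.2) and (2.4),

$$\alpha|||u^\star-v|||^2\le L|||u^\star-v|||\,|||u^\star-v_*|||+C\big(\eta(\mathcal R^+)+\|\operatorname{Res}(v)\|_{X(\mathcal T,q)'}\big)|||v_*-v|||.$$

The triangle and Young inequalities give

$$|||u^\star-v|||\lesssim|||u^\star-v_*|||+\eta(\mathcal R^+)+\|\operatorname{Res}(v)\|_{X(\mathcal T,q)'}. \tag{3.1}$$

**Step 2.** Since $|a-\sigma^\star|\le L|\nabla(u^\star-v)|$, the minimality of $\tau_v$ and (P2) imply

$$\eta^2\lesssim|||u^\star-v|||^2+\sum_{T\in\mathcal T}\operatorname{osc}(T,q)^2.$$

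Each $T\in\mathcal T\setminus\mathcal R$ is contained in an element of $\mathcal T_*$. These elements therefore contribute at most $\operatorname{Err}(\mathcal T_*,p)^2$ to the sum. For $T\in\mathcal R$, we have

$$\operatorname{osc}(T,q)\le\eta(T)+L\|\nabla(u^\star-v)\|_T.$$

Together with (3.1), this proves the claim. ∎

### 3.4. Termination of the error reduction

**Lemma 10.** *Let $c_\star:=\min\{1,\alpha/(8C_{\rm loc})\}$ and $N_\delta:=N_{\rm unif}(c_\star\delta)$. Step (i) of Algorithm 1 stops with some $m\le CN_\delta$, where $C$ depends only on $\mathcal T_0,\alpha,L$. Moreover, $|||u^\star-w|||\le\delta$.*

*Proof.* Each loop (a) is finite because $\Phi$ is a contraction. Choose $\mathcal T_*$ and a constant degree $p$ with

$$p^d\,\#\mathcal T_*=N_\delta,\qquad\operatorname{Err}(\mathcal T_*,p)\le c_\star\delta.$$

Consider a run with $m\ge8C_{\rm loc}$ and $p\le q<2p$. Whenever step (b) does not stop, we have $\eta>\alpha\delta/2$, and hence

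$$C_{\rm loc}\big(\operatorname{Err}(\mathcal T_*,p)+\|\operatorname{Res}(v)\|_{X(\mathcal T,q)'}\big)\le\alpha\delta/4<\eta/2.$$

Lemma 9 then gives $\eta\le2C_{\rm loc}\eta(\mathcal R^+)$. Consequently, step (c) adds at least

$$\sum_{T\in\mathcal R}\frac{\eta(\mathcal T[T])^2}{\eta^2}\ge\frac{\eta(\mathcal R^+)^2}{\eta^2}\ge\frac1{4C_{\rm loc}^2}$$

to the accounts of the fixed set $S(\mathcal T_*)$.

Every account stays below $2$. Indeed, each deposit is at most $1$, and a simplex leaves the mesh once its account reaches $1$. The run therefore has at most $8C_{\rm loc}^2\#\mathcal T_*$ steps that do not stop. It must stop if $m/q^d$ exceeds this number, which holds once $m>2^{d+3}C_{\rm loc}^2N_\delta$. The error bound is (2.4). ∎

## 4. Proof of Theorem 3 (instance optimality)

The following result needs no structure of the local costs.

**Proposition 11 (exact minimization over conforming meshes).** *Let $g:\mathbb F\to\mathbb N$ and $M\in\mathbb N$, and put*

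$$G(\mathcal T):=\#\mathcal T-\#\mathcal T_0+\sum_{T\in\mathcal T}g(T).$$

*There is a procedure that returns a minimizer of $G$ over $\mathbb T$ if $\min G\le M$, and otherwise reports that $\min G>M$. It evaluates $g$ on $O(M)$ simplices, and the number of its other operations is polynomial in $M$. The constants depend only on $\mathcal T_0$.*

*Proof.* **Step 1 (the network).** The nodes are a source, a sink, and all $K\in\mathbb F$. The arcs are as follows.

| arc | capacity |
|---|---|
| source $\to K$, for $K\in\mathcal T_0$ | $g(K)$ |
| $K\to K'$, for each child $K'$ of $K$ | $g(K')$ |
| $K\to$ parent of $K$ | $\infty$ |
| $K\to K'$, for $K'\in P(K)\setminus\{K\}$ | $\infty$ |
| $K\to$ sink | $1$ |

Each simplex is incident to a bounded number of arcs.

For a finite set $S\subset\mathbb F$, consider the total capacity of the arcs that leave $\{\text{source}\}\cup S$. It is finite exactly if $S$ is closed. In that case, $S=S(\mathcal T)$ by Lemma 8. The leaving arcs are then the $\#S$ sink arcs and one arc of capacity $g(T)$ for each $T\in\mathcal T$. The capacity of this cut is therefore $G(\mathcal T)$. In particular, every finitely supported flow has value at most $\min G$.

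**Step 2 (the procedure).** We use the augmenting path method [FF56], starting from the zero flow. Call a simplex *full* if its sink arc carries flow.

Perform a breadth-first search from the source along residual arcs, that is, along unsaturated arcs and along reversed arcs that carry flow. Interrupt it at the first simplex that is not full. Send one unit along the path found and then into the sink. This is possible because all finite capacities are integers. Repeat, and report $\min G>M$ if the flow reaches the value $M+1$. By Step 1, this report is correct.

After $F$ augmentations, exactly $F$ simplices are full. A search continues only from full simplices, so it inspects $O(F+1)$ arcs. Full simplices remain full, so only $O(M)$ simplices are ever inspected. Their generations are $O(M)$, since an arc changes the generation by at most one. The sets $P(K)$ are found by descending from $\mathcal T_0$ through the simplices that contain the midpoint of the refinement edge. This proves the cost bounds.

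**Step 3 (optimality).** Suppose that a search ends without reaching a simplex that is not full, at flow value $F\le M$. The set $S$ of reached simplices is finite. All arcs leaving $\{\text{source}\}\cup S$ are saturated, and no arc entering this set carries flow. The capacity of the cut is thus $F$. By Step 1, $S=S(\mathcal T)$ for some $\mathcal T\in\mathbb T$, and $G(\mathcal T)=F\le\min G$. The procedure returns $\mathcal T$. ∎

*Proof of Theorem 3.* **Step 1.** By Lemma 10, step (i) returns $w$ with $|||u^\star-w|||\le\delta$. Let $(\mathcal T_*,p^*)$ attain $N:=N(\delta)$, with approximation $v_*$. Then

$$\sum_{T\in\mathcal T_*}e(T,p^*_T)^2\le|||w-v_*|||^2\le4\delta^2.$$

For $m\ge N$, all degrees $p_T^*$ are admissible in the definition of $g_m$. Since $\#\mathcal T_*\le N$, we obtain

$$G_m(\mathcal T_*)\le\#\mathcal T_*+\sum_{T\in\mathcal T_*}\big((p_T^*)^d+1+m\delta^{-2}e(T,p_T^*)^2\big)\le3N+4m\le7m.$$

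Hence step (ii) stops with some $m<2N$.

**Step 2.** For the selected $\mathcal D=(\mathcal T,p)$, the bound $G_m(\mathcal T)\le7m$ implies

$$|\mathcal D|\le7m<14N(\delta),\qquad\sum_{T\in\mathcal T}e(T,p_T)^2\le7\delta^2.$$

Lemma 7 gives $|||w-u_\delta|||\le\sqrt7\,C_{\rm pot}\delta$. With (2.2), the theorem holds with

$$C_{\rm err}=1+\sqrt7\,C_{\rm pot},\qquad C_{\rm opt}=14\cdot2^dC_{\rm nb}.\qquad∎$$

## 5. Proof of Theorem 4 (overall computational cost)

**Step 1 (dimensions).** Each execution of (c) deposits at most $C_{\rm nb}$ in total. Each marked simplex has received at least $1$ and is marked only once. A run therefore marks at most $C_{\rm nb}m/q^d$ simplices. By (2.1), all its meshes satisfy

$$q^d\,\#\mathcal T\lesssim q^d\,\#\mathcal T_0+m\lesssim m.$$

Lemma 10 gives $m\lesssim N_\delta$. Theorem 3 and (2.3) give $|\mathcal D_\delta|\lesssim N(\delta)\le N_\delta$.

**Step 2 (linearization).** The number of executions of (a)–(d) is at most $\sum_m\sum_qm/q^d\lesssim N_\delta$. Put $F_0:=\|\operatorname{Res}(0)\|_{H^{-1}(\Omega)}$. For $v\in X:=X(\mathcal T,q)$, strong monotonicity gives

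$$\alpha|||v|||\le F_0+\|\operatorname{Res}(v)\|_{X'}.$$

Thus all Galerkin solutions and all starting values in (a) have norm at most $F_0/\alpha+\delta$. The discrete residual norm is at most $L$ times the distance to the Galerkin solution. By contraction, each loop (a) needs $O(\Lambda_\delta)$ steps.

**Step 3 (operations).** A Banach–Picard step, an evaluation of the estimator, and a refinement each have cost polynomial in $N_\delta$.

In step (ii), we have $m<2N(\delta)\le2N_\delta$. Each $K\in\mathbb F$ is either contained in an element of the mesh of $w$ or is a union of such elements. Hence $g_m(K)$ is obtained from at most $m$ polynomial least-squares problems, at polynomial cost. Proposition 11 with $M=7m$ bounds the remaining work in (ii).

Step (iii) is one linear system, whose right-hand side is integrated on the overlay of two meshes of size $O(N_\delta)$. Summation proves the theorem. ∎

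## 6. Proof of Theorem 5 (weighted analytic regularity)

In this section, $u:=u^\star$ and $M(x):=1+|\nabla u(x)|$. Assumption (A) controls $A$ only on balls of radius $\kappa M(x)$ around $\nabla u(x)$. We must therefore exclude that $\nabla u$ is small at one point and very large at another point with comparable distance from the corner.

### 6.1. The gradient near a corner

We use the classical link between planar elliptic equations and quasiregular maps [GT01, Ch. 12]. Identify $\mathbb R^2$ with $\mathbb C$. The following facts can be found in [AIM09, Chs. 3 and 5].

**(Q1)** Let $k<1$ and $h_0\ge0$ be constants. If $G\in W^{1,2}(B_2)$ satisfies $|\bar\partial G|\le k|\partial G|+h_0$, then

$$\|G\|_{C^\beta(\overline B_1)}\le C\big(\|G\|_{L^2(B_2)}+h_0\big),$$

where $\beta\in(0,1)$ and $C$ depend only on $k$. This follows from the local $W^{1,t}$ estimate for the Beltrami equation with $t>2$ close to $2$.

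**(Q2)** Every measurable $\nu$ on the unit disc with $|\nu|\le k<1$ is the Beltrami coefficient of a quasiconformal self-map $\chi$ of the disc with $\chi(0)=0$. Locally, every $W^{1,2}$ solution of $\bar\partial G=\nu\,\partial G$ is a holomorphic function of $\chi$. Near $0$, the map $\chi$ is Hölder continuous, and $|\chi(\zeta_1)|\simeq|\chi(\zeta_2)|$ whenever $|\zeta_1|\simeq|\zeta_2|$.

**Lemma 12.** *Under the assumptions of Theorem 5, there are $\gamma,\beta\in(0,1)$ and $\tau_0>0$ such that, for all $x\in\overline\Omega$ with $r(x)>0$ and all $y,y'\in\overline\Omega\cap B_{\tau_0r(x)}(x)$,*

$$M(x)\le Cr(x)^{\gamma-1},\qquad|\nabla u(y)-\nabla u(y')|\le CM(x)\Big(\frac{|y-y'|}{r(x)}\Big)^\beta. \tag{6.1}$$

*The constants depend only on $\Omega,A,f$.*

*Proof.* **Step 1 (a Beltrami inequality).** Difference quotients show that $u\in H^2$ away from the corners, up to the sides. Thus

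$$DA(\nabla u):D^2u=-f,$$

and the symmetric part of $DA$ has eigenvalues in $[\alpha,L]$. For the complex gradient $g:=u_{x_1}-iu_{x_2}$, this implies

$$|\bar\partial g|\le k|\partial g|+\frac{|f|}{2\alpha},\qquad k:=\frac{L-\alpha}{L+\alpha}<1. \tag{6.2}$$

On each side, $\nabla u$ is normal, so $g$ takes values in a fixed line through $0$. Reflecting both the argument and the value preserves (6.2). By (Q1), $\nabla u$ is Hölder continuous up to the boundary away from the corners. It remains to prove (6.1) near one corner.

**Step 2 (growth).** Place the corner at $0$, so that

$$\Omega\cap B_R=\{z:|z|<R,\ 0<\arg z<\omega\},\qquad\omega\in(0,2\pi)\setminus\{\pi\}.$$

Test the equation with $\varphi^2u$, where $\varphi$ is a cut-off function between $B_\rho$ and $B_{2\rho}$. Since $u$ vanishes on the sides, the Poincaré inequality on the annular sector gives

$$\|\nabla u\|_{\Omega\cap B_\rho}^2\le C\|\nabla u\|_{\Omega\cap(B_{2\rho}\setminus B_\rho)}^2+C\rho^4.$$

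Hole filling yields $\|\nabla u\|_{\Omega\cap B_\rho}\lesssim\rho^\gamma$ for some $\gamma\in(0,1)$.

Put $G(t):=g(Re^t)$ for $\operatorname{Re}t<0$ and $0<\operatorname{Im}t<\omega$. Its traces lie in $i\mathbb R$ on the lower side and in $ie^{-i\omega}\mathbb R$ on the upper side. The rules

$$G(\bar t)=-\overline{G(t)},\qquad G(t+2i\omega)=e^{-2i\omega}G(t) \tag{6.3}$$

therefore extend $G$ to a $W^{1,2}_{\rm loc}$ function on the half-plane $\{\operatorname{Re}t<0\}$. It satisfies

$$|\bar\partial G|\le k|\partial G|+Ce^{\operatorname{Re}t}.$$

The energy bound and (Q1) give $|G(t)|\lesssim e^{(\gamma-1)\operatorname{Re}t}$ for $\operatorname{Re}t\le-3$. This is the first estimate in (6.1).

**Step 3 (removing the load).** Let $\nu$ be the projection of $\bar\partial G/\partial G$ onto the closed disc of radius $k$, with $\nu:=0$ where $\partial G=0$. Then

$$\bar\partial G=\nu\,\partial G+h,\qquad|h|\lesssim e^{\operatorname{Re}t}.$$

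The coefficient $\nu$ is $2i\omega$-periodic, and $h$ obeys the second rule in (6.3). Extend both by zero to $\operatorname{Re}t\ge0$.

Let $\mathcal H$ be the Hilbert space of functions on $\mathbb C$ that obey this rule and are square integrable over one period strip. Then $h\in\mathcal H$. The Fourier modes in $\mathcal H$ are

$$e^{i\xi\operatorname{Re}t+i\lambda\operatorname{Im}t},\qquad\xi\in\mathbb R,\quad\lambda\in-1+\tfrac\pi\omega\mathbb Z.$$

The symbols of $\bar\partial$ and $\partial$ both have modulus $\frac12(\xi^2+\lambda^2)^{1/2}$. This is bounded below because $\omega\notin\pi\mathbb Z$. Hence $\bar\partial^{-1}$ is bounded on $\mathcal H$, and $\mathcal S:=\partial\bar\partial^{-1}$ is unitary. The function

$$G_1:=\bar\partial^{-1}(1-\nu\mathcal S)^{-1}h\in\mathcal H$$

solves $\bar\partial G_1=\nu\,\partial G_1+h$. It is bounded by (Q1). The difference $G_0:=G-G_1$ solves $\bar\partial G_0=\nu\,\partial G_0$ in the half-plane.

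**Step 4 (Harnack inequality).** The map $\zeta=e^{\pi t/\omega}$ transports the periodic coefficient $\nu$ to the punctured unit disc. Let $\chi$ be the corresponding map from (Q2). Then $G_0$ is a multivalued holomorphic function of $\chi(\zeta)$, which is multiplied by $e^{-2i\omega}$ after one turn around $0$. Hence

$$|G_0(t)|=|\chi(\zeta)|^{-\omega/\pi}\,|H(\chi(\zeta))|$$

for a single-valued holomorphic function $H$ on the punctured disc.

By Step 2, $|G_0|$ is bounded near $\zeta=0$ by a negative power of $|\zeta|$. Since $\chi$ is Hölder continuous, it is also bounded by a negative power of $|\chi(\zeta)|$. Thus $H$ has at most a pole at $0$. Consequently, either $G_0=0$, or $|G_0(t)|\simeq|\chi(\zeta)|^\vartheta$ for some $\vartheta\in\mathbb R$ and all small $\zeta$.

Since $G_1$ is bounded, we have $1+|G|\simeq1+|G_0|$. The last property in (Q2) now shows that

$$1+|G(t')|\simeq1+|G(t)|\qquad\text{for }|t'-t|\le2$$

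whenever $-\operatorname{Re}t$ is sufficiently large. Applying (Q1) once more gives

$$\|G\|_{C^\beta(\overline B_1(t))}\lesssim1+|G(t)|.$$

In the original variables, this is the second estimate in (6.1). ∎

### 6.2. A uniform local analyticity estimate

The next lemma is a quantitative form of Morrey's theorem [Mor58]. Because uniformity of the constants matters, we include a proof. It uses the parameter trick known from [Ang90].

**Lemma 13.** *Given $\alpha,\kappa,L_1>0$ and $\beta\in(0,1)$, there are $\varepsilon_0,c_0>0$ with the following property. Let $U$ be the unit disc or the upper unit half-disc, and assume:*

- *$\widetilde A$ is holomorphic on $\{|\zeta|<\kappa\}\subset\mathbb C^2$, with $\widetilde A(0)=0$ and $|D\widetilde A|\le L_1$. On real arguments it is real and $\alpha$-strongly monotone.*
- *$F$ is holomorphic on $\{|y|<2\}\subset\mathbb C^2$, real on real arguments, and $|F|\le\varepsilon_0$.*
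- *$v$ is a real weak solution of $-\operatorname{div}\widetilde A(\nabla v)=F$ in $U$ with $\|v\|_{C^{1,\beta}(\overline U)}\le\varepsilon_0$. In the half-disc case, $v=0$ on the flat side.*

*Then $v$ extends holomorphically to $\{|y|<c_0\}\subset\mathbb C^2$, and $|\nabla v|\le\kappa/2$ there.*

*Proof.* **Step 1.** Fix a smooth domain $U'$ with $U\cap B_{1/2}\subset U'\subset U$. Fix $\varphi\in C_c^\infty(B_{1/2})$ equal to $1$ near $0$. Put

$$\Psi_a(y):=y+\varphi(y)a,\qquad J_a:=\det D\Psi_a,$$

where $a$ is restricted to the tangential direction in the half-disc case. For small real $a$, the function $v_a:=v\circ\Psi_a$ solves

$$-\operatorname{div}\big(J_aD\Psi_a^{-1}\widetilde A(D\Psi_a^{-\top}\nabla v_a)\big)=J_a\,F\circ\Psi_a\ \text{ in }U',\qquad v_a=v\ \text{ on }\partial U'. \tag{6.4}$$

This problem also makes sense for small complex $a$. Write the flux in (6.4) as $D\widetilde A(0)\nabla v_a+\mathcal N(a,\nabla v_a)$. Since $C^\beta$ is a Banach algebra, $\mathcal N$ is holomorphic on a fixed neighborhood of the origin, with values in $C^\beta$. It satisfies $\mathcal N(a,0)=0$, and its Lipschitz constant in the second argument is $O(|a|+\varrho)$ on the ball of radius $\varrho$.

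Apply the $C^{1,\beta}$ Schauder estimate [GT01, §8.11] for the constant-coefficient operator $\operatorname{div}(D\widetilde A(0)\nabla\cdot)$. For small fixed $\varepsilon_0$ and $c$, and for $|a|<c$, it turns (6.4) into a contraction on a ball of radius $C\varepsilon_0$ in $C^{1,\beta}(\overline{U'};\mathbb C)$. The fixed point is holomorphic in $a$, being a uniform limit of holomorphic iterates. For real $a$ it equals $v\circ\Psi_a$, by uniqueness. Hence

$$a\mapsto\nabla v_a(0)=\nabla v(a)$$

extends holomorphically to $|a|<c$ and is bounded by $C\varepsilon_0$. This settles the case of the disc.

**Step 2.** In the half-disc case, Step 1 shows that the Cauchy data of $v$ on the flat side are analytic near $0$, with uniform radius and bound. The side is non-characteristic, since $\partial_2\widetilde A_2\ge\alpha$ on real arguments. The Cauchy–Kovalevskaya theorem gives a holomorphic solution $\widetilde v$ with the same data. Its radius and bound are uniform, because the majorants depend only on the stated constants. After shrinking the radius, $|\nabla\widetilde v|\le\kappa/2$.

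By Schauder theory, $v$ is smooth up to the flat side. Thus $v-\widetilde v$ solves a linear elliptic equation with smooth coefficients and zero Cauchy data. Unique continuation [Aro57] gives $v=\widetilde v$ on the common half-disc. ∎

### 6.3. Proof of Theorem 5

Let $x_0\in\overline\Omega$ and $\rho:=\tau r(x_0)>0$, where $\tau\le\tau_0$ is small. Suppose that $\Omega\cap B_\rho(x_0)$ is a disc, or a half-disc with $x_0$ on its flat side. With $\xi_0:=\nabla u(x_0)$ and $M_0:=M(x_0)$, define

$$v(y):=\frac{u(x_0+\rho y)-u(x_0)-\rho\,\xi_0\cdot y}{\rho M_0},$$

$$\widetilde A(\zeta):=\frac{A(\xi_0+M_0\zeta)-A(\xi_0)}{M_0},\qquad F(y):=\frac{\rho}{M_0}f(x_0+\rho y).$$

Then $-\operatorname{div}\widetilde A(\nabla v)=F$. In the half-disc case, $\xi_0$ is normal to the flat side, so $v$ vanishes there. By (A), $\widetilde A$ satisfies the hypotheses of Lemma 13 with constants independent of $x_0$. Lemma 12 gives $\|v\|_{C^{1,\beta}}\lesssim\tau^\beta$. For small $\tau$, the function $F$ is holomorphic on $\{|y|<2\}$ with $|F|\lesssim\tau$.

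Lemma 13 therefore applies, after a rotation, for all sufficiently small $\tau$, uniformly in $x_0$. It shows that $u$ and $\sigma^\star=A(\xi_0)+M_0\widetilde A(\nabla v)$ extend holomorphically to the complex ball of radius $c_0\tau r(x_0)$ around $x_0$, where

$$|\nabla u|+|\sigma^\star|\lesssim M_0\lesssim r(x_0)^{\gamma-1}.$$

First use this with one fixed $\tau$ for all boundary points other than the corners. This covers all $x\in\Omega$ with $\operatorname{dist}(x,\partial\Omega)\le c\,r(x)$, for some $c>0$. For the remaining points, use the disc case with a fixed $\tau\le c$. ∎

## 7. Proof of Theorem 6 (exponential convergence)

**Step 1 (a comparison mesh).** Decrease $c_1$ so that $f$ also extends holomorphically and boundedly to the balls of Theorem 5. For $n\ge1$, start from $\mathcal T_0$ and refine $2n$ times, each time marking the elements that contain a corner. By (2.1), the resulting mesh has $O(n)$ elements. Those containing a corner have diameter $O(2^{-n})$. By shape regularity, all others satisfy $h_T\lesssim\min_Tr$.

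Now refine all elements a fixed number of times. This gives a mesh $\mathcal T_*$ with $\#\mathcal T_*\lesssim n$ in which every element $T$ satisfies one of the following:

1. $T\subset\{r\le C2^{-n}\}$.
2. $h_T\le\frac12c_1\min_Tr$.

**Step 2 (approximation).** On elements of the first kind, approximate $u^\star$, $\sigma^\star$, and $f$ by zero. By Theorem 5, the total contribution to the squared error is at most

$$C\int_{\{r\le C2^{-n}\}}r^{2\gamma-2}\,dx\lesssim2^{-2\gamma n}.$$

On elements of the second kind, use Taylor polynomials at an interior point, of degree $n$ for $u^\star$ and of degree $n-1$ for $\sigma^\star$ and $f$. Cauchy's estimate along complex lines bounds the errors in $\nabla u^\star$, $\sigma^\star$, and $f$ pointwise by $C2^{-n}r^{\gamma-1}$.

Since $r^{\gamma-1}\in L^2(\Omega)$, Lemma 7 yields

$$\operatorname{Err}(\mathcal T_*,n+1)\lesssim2^{-\gamma n},\qquad(n+1)^2\,\#\mathcal T_*\lesssim n^3.$$

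**Step 3 (conclusion).** Choosing $n\simeq|\log\delta|$ shows that

$$N(\delta)\le N_{\rm unif}(c_\star\delta)\lesssim|\log\delta|^3.$$

Theorem 3 gives $|\mathcal D_\delta|\lesssim|\log\delta|^3$. Hence $\delta\le\exp(-b|\mathcal D_\delta|^{1/3})$ for some $b>0$, and the error estimate follows. Since $\Lambda_\delta\lesssim|\log\delta|$, Theorem 4 gives the cost. ∎

## 8. Examples and limitations

### 8.1. Material laws

Let $A(\xi)=\mu(|\xi|^2)\xi$ satisfy (1.2). Suppose that $\mu(t)=\phi(1+t)$, where $\phi$ is bounded and holomorphic on $\{|z|>1/2,\ |\arg z|<\theta\}$ for some $\theta>0$.

If $\kappa$ is small and $|\zeta-\xi|<2\kappa(1+|\xi|)$, then $1+\zeta\cdot\zeta$ lies in this set, so that $|A(\zeta)|\lesssim1+|\xi|$. Cauchy's estimate then gives the condition on $A$ in (A). This covers the two laws tested in [HPSV21],

$$\mu(t)=2+(1+t)^{-1/2}\qquad\text{and}\qquad\mu(t)=1+\frac{\ln(1+t)}{1+t},$$

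and the Carreau laws $\mu(t)=\mu_\infty+(\mu_0-\mu_\infty)(1+t)^{-\lambda}$ with $0<\mu_\infty<\mu_0$ and $0<\lambda<1/2$. In particular, Theorem 6 applies to the second law on the L-shaped domain with $f=1$ and homogeneous Dirichlet conditions.

### 8.2. Limits of the analysis

The cost in Theorem 4 is polynomial, and we do not prove that it is linear in the size of the output. It refers to the model of Section 2.4, with exact element integrals. Theorems 3 and 4 compare with isotropic bisection meshes, which in three dimensions cannot be expected to resolve edge singularities at an exponential rate. The proof of Theorem 5 is specific to two dimensions and is given for Dirichlet conditions. We report no numerical experiments.
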